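# Fundamental groups and non-asphericity of strata of abelian differentials in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $g\ge 3000$, we prove that the orbifold fundamental group of every non-hyperelliptic component of every projectivized stratum of holomorphic abelian differentials is a framed mapping class group, and that none of these components is aspherical. This includes the minimal strata.

## 1. Introduction

Let $\mu=(m_1,\dots,m_n)$ be a partition of $2g-2$, and let $\mathcal C$ be a component of the projectivized stratum $\mathbb P\mathcal H(\mu)$. A differential defines a framing $\phi$ of the complement of its zeros, so the monodromy $\pi_1^{orb}(\mathcal C)\to \mathrm{Mod}_{g,n}$ lands in the stabilizer $\mathrm{Mod}_{g,n}[\phi]$. Kontsevich and Zorich [KZ1] conjectured that every component is aspherical, with fundamental group commensurable to some mapping class group. This holds for hyperelliptic components. For the others, the best previous results are the following.

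* **Image.** For $g\ge5$, the image of the monodromy is $\mathrm{Mod}_{g,n}[\phi]$ (Calderon–Salter [CS]).
* **Kernel.** Salter [Sa] proved injectivity when $g\ge d+\max(r+4,7)$, where $r$ is the number of multiple zeros and $d$ is their total order. This requires more than $g$ simple zeros. Tosteson's h-principle [To] also requires many simple zeros. Injectivity fails for some strata of genus 3 and 4, by work of Wajnryb, Looijenga–Mondello and Giannini (see [Sa, §1]).
* **Asphericity.** Several strata of genus 3 are aspherical [LM]. Chen, Huang, Qiu and Yu [CHQY] recently disproved asphericity for the principal strata with $g\geq3$, and gave further counterexamples.

We answer both questions for all strata of large genus.

**Theorem A.** *Let $g\ge3000$, and let $\mathcal C$ be any non-hyperelliptic component of any stratum $\mathbb P\mathcal H(\mu)$ of genus $g$. Then the monodromy is an isomorphism*
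$$\pi_1^{orb}(\mathcal C)\cong \mathrm{Mod}_{g,n}[\phi].$$
*In particular, every component of the preimage of $\mathcal C$ in the Teichmüller space $\mathcal T_{g,n}$ is simply connected.*

**Theorem B.** *Under the same hypotheses, $\pi_k^{orb}(\mathcal C)\otimes\mathbb Q\ne0$ for some $k\geq2$. Thus for $g\ge3000$, a component of a stratum, projectivized or not, is aspherical if and only if it is hyperelliptic.*

It follows that these fundamental groups are residually finite, and that these framed mapping class groups are finitely presented. We have not optimized the bound 3000.

**Method.** Lee and Tahar [LT] study one-dimensional meromorphic strata through cells defined by saddle connections. We work with the cells defined by vertical strips, in every dimension. Cutting along a strip gives a smaller meromorphic stratum, and we show that an essential loop can always be found in one of these smaller strata (§5). Repeated cutting trades genus for poles, and with enough poles an Abel–Jacobi argument excludes essential loops (§4). The main difficulty is that the strips may form a hyperelliptic pattern, which never produces more than two poles. We show that this pattern can be avoided.

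The use of the Abel–Jacobi map follows [Sh, Sa]. The use of flips and pentagons is in the spirit of [BS, KQ].

## 2. Framed surfaces and vertical strips

A *framed surface* $S$ is a compact oriented surface with the following data.

* Every component has nonempty boundary and at least one marked interior point, called a *zero*.
* Every boundary circle carries $2(b-1)\ge2$ *corners*, alternately sources and sinks. We call the circle a *pole of order $b$*, and the intervals between its corners *sides*.
* There is a homotopy class of vector fields that vanish only at zeros and corners, run along each side from source to sink, are radial at the corners, and have index $-m$ at a zero of *order* $m$.

Zeros have positive order, except that order 0 is allowed in this section, in Proposition 4.1(a), and for the surface $T$ in §6. We also allow *cylindrical* framed surfaces. These are closed and connected, with one interior source and one interior sink in place of the boundary.

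A differential whose poles have order at least 2 defines a framed surface: blow up the poles and take the upward vertical field. A differential with just two poles, both simple and surrounded by nonvertical closed geodesics, defines a cylindrical one. Let $Y(S)$ be the space of differentials together with an isotopy class of identifications of their framed surface with $S$. It is a complex manifold of dimension $N=\operatorname{rk}H_1(X\setminus\text{poles},\text{zeros})$. If $S$ is connected and not cylindrical, $Y(S)$ covers a union of components of a stratum.

*Arcs* are simple, avoid the zeros, run from a source to a sink, and are taken up to isotopy. The winding number $w$ of arcs and curves satisfies
$$w(T_c(a))=w(a)+\langle a,c\rangle\, w(c). \tag{1}$$
By (1) and the Euclidean algorithm, every one-holed torus contains a nonseparating curve with $w=0$.

An arc is *admissible* if $w=0$. A *system* is a set $A$ of distinct admissible arcs with disjoint interiors, none isotopic to a side. Cutting along $A$ gives a framed surface $S_A$. The system is *nonseparating* if $S_A$ is connected, and *full* if $S_A$ consists of discs with one zero each. Let $U_A\subset Y(S)$ be the open set where every arc of $A$ is represented by a vertical line.

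The following facts are consequences of the standard strip decomposition (see [Bo, BS, HKK]).

**Strips.** The vertical lines from pole to pole form half-planes, one for each side, and strips of finite width. The strips define a system. On the dense set of surfaces without vertical saddle connections, this system is full and has $N$ arcs. Each strip is then crossed by one saddle connection, and the periods of these can be any $N$ numbers with positive real part.

**Cutting.** Cutting $X\in U_A$ along $A$ and attaching half-planes gives a surface $X_A\in Y(S_A)$. The map $U_A\to Y(S_A)$ is a bundle. Its fibres record the widths and shears of the strips, and are contractible.

**Rotation.** If $S$ is not cylindrical, multiplication by $e^{i\theta}$ lifts to a flow on $Y(S)$. Let $\rho$ slide both endpoints of an arc to the next corner and reverse the orientation of the arc. Rotation through the angle $\pi$, in the appropriate sense, takes $U_A$ onto $U_{\rho A}$.

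To *flip* $e\in A$ is to replace $e$ by $\rho e$, computed in $S_{A\setminus e}$. If $A'$ is the result, rotation in $Y(S_{A\setminus e})$ homotopes $U_A$ into $U_{A'}$.

Sliding one endpoint past two corners changes $w$ by $\pm1$. So every free isotopy class of arcs joining two different poles contains exactly one $\rho$-orbit of admissible arcs.

**Symmetry.** Call a connected differential $(X,\omega)$ *symmetric* if it has an involution $\iota$ with $\iota^*\omega=-\omega$ that acts by $-1$ on $H_1(X\setminus\text{poles},\text{zeros};\mathbb Q)$. In genus at least 2, the symmetric differentials form exactly the hyperelliptic components [KZ2, Bo]. A symmetric differential has at most one pole, or two poles of equal order.

Write $Y(S)^\circ$ for the non-symmetric part of $Y(S)$. For nonseparating $A$, let $U_A^\circ\subset U_A$ be the preimage of $Y(S_A)^\circ$.

**Lemma 2.1.** *Let $A$ be nonseparating and $X\in U_A$.*

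1. *If $X$ is symmetric, its involution preserves every strip, and $X_A$ is symmetric.*
2. *If $X_A$ is symmetric and its involution exchanges the two copies of each arc of $A$, then $X$ is symmetric.*
3. *Suppose $A=B\cup B'$ and $S_A$ has genus at least 2. If $X_B$ and $X_{B'}$ are symmetric, so is $X_{B\cap B'}$.*

*Proof.* (1) Let $\gamma$ be a saddle connection crossing a strip. Its image $\iota\gamma$ is homologous to $-\gamma$, so it meets the same strip. Hence $\iota$ preserves each strip and descends to $X_A$.

(2) Extend the involution over each strip by a half-turn.

(3) By (1), both involutions descend to $X_A$, where they equal the unique hyperelliptic involution. This involution therefore exchanges the two copies of every arc outside $B\cap B'$. Apply (2). ∎

In particular $U_A^\circ\subset U_B^\circ\subset Y(S)^\circ$ for $B\subset A$. The next lemma is a version of "walls have ends" [BS, BMQS].

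**Lemma 2.2.** *Let $Y'\subset Y(S)$ be the set of surfaces with at least $N-1$ strips. Its preimage in any connected covering of a component of $Y(S)$ is connected.*

*Proof.* We induct on $N$, allowing $S$ to be disconnected. The case $N\le1$ is trivial. The induction hypothesis for $S_a$ shows that the preimage of $Y'$ is connected and dense in each component of the preimage of $U_a$. So it suffices to prove the assertion for the set $\bigcup_a U_a$ of surfaces with at least one strip. If $S$ is cylindrical, this is all of $Y(S)$, so assume it is not.

Call a saddle connection *exposed* if it lies on the boundary of an embedded open half-plane. A nonvertical exposed saddle connection is crossed by vertical lines tending to a pole. These lines cannot lie in vertical half-planes, so there is a strip. A surface without strips has a vertical exposed saddle connection, since otherwise it is a union of cones and $N=0$. Hence each rotation orbit contains surfaces without strips for at most one angle modulo $\pi$.

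Every component contains a surface $X_*$ all of whose rotations have strips. To see this, start with a full system. Choose the $N\ge2$ crossing saddle connections to have distinct slopes, decreasing from left to right among the strips ending at each sink. They form concave chains, so all are exposed.

Now take a path $X_t$ in the covering, from a surface with a strip to a fixed lift of $X_*$. The excluded angle is a continuous function from a closed subset of $[0,1]$ to $\mathbb R/\pi\mathbb Z$. Extend it to a continuous function $\beta$ on $[0,1]$ with $\beta(0)\ne0$, and lift $\beta$ to $\mathbb R$. The path $e^{i(\beta(t)-\beta(0))}X_t$ consists of surfaces with strips and ends on the orbit of the chosen lift of $X_*$. ∎

## 3. Topological lemmas

By a *covering* we now mean a principal bundle with discrete group. It is trivial if and only if it has a section.

**Lemma 3.1.** *Let $\mathcal K$ be a simply connected complex. Attach to each simplex $\sigma$ of dimension at most 2 a nonempty subspace $W_\sigma$ of a space $W$, decreasing in $\sigma$ and connected when $\dim\sigma\le1$. If a covering of $W$ is trivial over every $W_v$, it has sections $s_v$ over the $W_v$ such that $s_v=s_{v'}$ on $W_{vv'}$ for every edge $vv'$.*

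*Proof.* The sets of sections over the $W_v$ are identified along edges, compatibly around triangles. They form a local system on $\mathcal K$, which must be trivial. ∎

Suppose a surface has one source and one sink, both on the boundary. Two disjoint arcs are *linked* if their left-to-right orders at the source and at the sink are opposite. A system is *fully linked* if every two of its arcs are linked. These are the disordered systems of [HVW].

Let $F$ be a connected surface with boundary and punctures, with sources and sinks marked on the boundary, and with a winding number function. Let $\mathcal K(F)$ be one of the following complexes.

* **(K1)** Fix a nonempty set of source–sink pairs. The simplices are the nonseparating systems of arcs joining these pairs.
* **(K2)** There is one source and one sink. The vertices are the nonseparating systems of two unlinked arcs. A set of vertices spans a simplex if its union is a nonseparating system.
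* **(K3)** There is one source and one sink. The simplices are the fully linked nonseparating systems.

**Lemma 3.2.** *For $k\in\{-1,0,1\}$, the complex $\mathcal K(F)$ is $k$-connected if $F$ has genus at least $10(k+2)$. The same holds for (K1) on a cylindrical surface.*

*Proof.* We use Harer's theorem ([Ha]; see [Wa, §4]). For disjoint nonempty finite sets $\Delta_0,\Delta_1$ on the boundary of a connected surface of genus $h$, the complex of nonseparating collections of arcs from $\Delta_0$ to $\Delta_1$ is $(2h-2)$-connected. Call such arcs *auxiliary*. They satisfy no winding condition.

*A cone construction.* Choose an allowed source and sink. Cut successively along nonseparating auxiliary arcs as follows.

* The arc $b_1$ runs from a point just to the right of the source to a point just beside the sink. That point is on the right for (K2) and on the left for (K3).
* The arc $b_2$ has both ends on one copy of $b_1$, and $b_3$ joins the two copies of $b_2$.
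* The arcs $b_4,b_5$ repeat the previous step on another part of that copy of $b_1$.

The genus drops by at most 3. Whatever arcs are chosen, $b_2,\dots,b_5$ span a subsurface of genus 2 attached to $b_1$. It contains a nonseparating curve $c$ with $w(c)=\pm1$, namely a band sum of curves with $w=0$ in its two handles.

Extend $b_1$ along the boundary to the source and sink, reroute it through this subsurface to cross $c$ once, and twist about $c$ until it is admissible. Adding this arc to any nonseparating system of the cut surface gives a nonseparating system of $F$. In case (K3), the new arc is linked with all arcs of the cut surface. In case (K2), perform the construction twice to obtain an unlinked pair.

So the complex of the cut surface lies in the star of a vertex of $\mathcal K(F)$. In particular $\mathcal K(F)\neq\emptyset$. For (K1), this needs only genus at least 3.

*Induction on $k$.* We give the case $k=1$. The case $k=0$ is the same, with a nonconstant locally constant function in place of a covering.

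Let $E$ be a nontrivial covering of $\mathcal K(F)$, and fix two unmarked boundary points. We claim that $E$ is nontrivial over $\mathcal K(F_b)$ for some nonseparating auxiliary arc $b$ joining them. Otherwise, apply Lemma 3.1 to Harer's complex and the subcomplexes $\mathcal K(F_\tau)$, which are connected by induction. For a vertex or edge $\sigma$ of $\mathcal K(F)$, the $\tau$ with $\sigma\in\mathcal K(F_\tau)$ form Harer's complex of $F_\sigma$, which is connected. So the sections glue to a section of $E$, a contradiction.

Use the claim to choose each arc of the cone construction. Then $E$ is nontrivial over a subcomplex of a star, which is absurd. The induction hypothesis was applied only in genus at least $10(k+2)-9$.

*The cylindrical case.* First apply the claim with auxiliary arcs joining the source to the sink, which reduces to the bordered case. The complex of these arcs is the image of Harer's complex on the surface blown up at the two points. An arc there and its image under one boundary twist have a common neighbour. So loops lift up to backtracking, and the image is simply connected. ∎

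**Lemma 3.3.** *In a sphere with punctures $c_0,c_1,c_2,\dots$, join an arc from $c_0$ to $c_1$ with an arc from $c_0$ to $c_2$ when they are disjoint. The resulting bipartite graph is connected.*

*Proof.* The pure mapping class group acts transitively on edges. Put $c_0$ at infinity and the other punctures in convex position, and take the edge formed by the outward rays from $c_1$ and $c_2$. Each standard pure braid generator $A_{ij}$ other than $A_{12}$ fixes one of these rays. The generator $A_{12}$ is redundant because the full twist is trivial. ∎

## 4. Many poles, and connectedness

In this section $S$ is connected and not cylindrical, with genus $h$, $n$ zeros and $p$ poles.

**Proposition 4.1.**

(a) *If $h=0$, then $Y(S)$ is contractible.*

(b) *If $h=n=p=1$, every component of $Y(S)$ is contractible.*

(c) *If $h\ge2$ and $n+p\ge4h+3$, then $Y(S)$ is nonempty, connected and simply connected.*

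*Proof.* Put $k=n+p$. If $h=0$ and $k=2$, then $Y(S)$ is a point. Otherwise, let $P(S)\subset\mathcal T_{h,k}$ be the locus where the prescribed divisor is canonical and gives the prescribed winding numbers on closed curves.

Over a point of $P(S)$, we must choose the differential and, at each pole, one of a $\mathbb Z$-family of boundary markings. The winding numbers of arcs between poles fix the $p-1$ differences of these choices. So $Y(S)\to P(S)$ is a principal $\mathbb C$-bundle. In (a), $P(S)=\mathcal T_{0,k}$. In (b), $P(S)$ parametrizes tori with a torsion point and covers $\mathcal T_{1,1}$. This proves (a) and (b).

For (c), fix a curve $C$ of genus $h$ with Jacobian $J$. Let $a_1,\dots,a_k$ be the signed orders divided by their greatest common divisor. Define $\alpha:C^k\to J$ by $\alpha(x)=\sum a_ix_i$. Let $Q\subset C^k$ be the configuration space, and let $F_v=\alpha^{-1}(v)\cap Q$. We claim that for *every* $v$, the fibre $F_v$ is nonempty and connected, and that
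$$1\to\pi_1F_v\to\pi_1Q\to\pi_1J\to1 \tag{2}$$
is exact.

Stratify $C^k$ by which points coincide. On a stratum with at least $2h-1$ clusters of nonzero total weight, $\alpha$ is a submersion, because a holomorphic form has only $2h-2$ zeros. The other strata form a closed set $B$. A cluster of weight zero has at least two points, so
$$\dim B\le k/2+h-1<k-h-2 .$$
Thus every fibre of $\alpha$ is a normal local complete intersection of dimension $k-h$, in which $F_v$ is dense.

The finite part of the Stein factorization of $\alpha$ has a local section through each of its points, so it is étale. It has degree one because $\alpha$ is surjective on $\pi_1$. Hence every $F_v$ is nonempty and irreducible.

Given $v$, take a general linear section $V\subset C^k$ of dimension $h+2$. It misses $B$ and is transverse to all strata of $\alpha^{-1}(v)$. The same then holds for all $v'$ near $v$, so the family $V\cap F_{v'}$ is locally trivial by Thom's isotopy lemma.

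Moreover, $\pi_1(V\cap F_{v'})\to\pi_1F_{v'}$ is an isomorphism. For general $V$, this is the Lefschetz theorem for smooth quasi-projective varieties [GM, II.1.2]. It follows for every $V$ with the stated properties, because these form a connected, locally trivial family. Thus the maps $\pi_1F_v\to\pi_1Q$ are locally constant in $v$, and all local monodromies act trivially on $\pi_1$ of the general fibre.

Shimada's theorem [Sh, Cor. 1.1] applies to a submersion of smooth varieties with nonempty irreducible fibres over a base with $\pi_2=0$. It gives the homotopy exact sequence for the general fibre when the local monodromies are trivial. This proves (2) for general $v$, and hence for all $v$.

By (2), the lift $\tilde\alpha:\tilde Q\to\mathbb C^h$ to universal covers has connected, simply connected fibres. The space $\tilde Q$ is the fibre of $\mathcal T_{h,k}\to\mathcal T_h$ over $C$. If the points move from one canonical divisor to another, the framing changes by the Poincaré dual of the lattice vector by which the Abel–Jacobi integral changes, as in the proof of Abel's theorem. So $P(S)$ meets $\tilde Q$ in exactly one fibre of $\tilde\alpha$.

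Therefore $P(S)\to\mathcal T_h$ is a submersion with 1-connected fibres. Such a map is 2-connected [GRW, Prop. 2.6], which proves (c). ∎

**Lemma 4.2.** *Suppose $h\ge2$ and $h+p\ge13$. Then $Y(S)^\circ\ne\emptyset$. Each of its components meets $U_A$ for some nonseparating system $A$ of $h-2$ arcs such that $S_A$ has genus 2 and $h+p-2$ poles.*

*Proof.* Build one such $A$ by repeatedly cutting along a nonseparating admissible arc with both ends on one pole. Such arcs exist by the cone construction. Then $U_A=U_A^\circ$ is nonempty by Proposition 4.1(c).

By Boissy [Bo, Thm. 1.2], the non-hyperelliptic components of a meromorphic stratum of genus at least 2 are distinguished by spin parity. The framing determines this parity. So all components of $Y(S)^\circ$ cover the same component of the stratum. Having a system of vertical lines of the stated type does not depend on the marking. ∎

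**Proposition 4.3.** *If $h\ge20$ and $h+p\ge103$, then $Y(S)^\circ$ is nonempty and connected.*

*Proof.* We induct on $h$. For $h=20$, use Proposition 4.1(c). For $h>20$, take the connected complex (K1) of arcs with both ends on the same pole. Cutting along a vertex $a$ preserves $h+p$, so $U_a^\circ$ is connected by induction. By Lemma 4.2, $U^\circ_{\{a,b\}}\ne\emptyset$ for every edge, and every component of $Y(S)^\circ$ meets some $U_a^\circ$. ∎

## 5. The reduction step

**Proposition 5.1.** *Let $S$ be a connected framed surface of genus $g\ge110$. Choose $\mathcal K$ in one of the following ways.*

**(I)** *$\mathcal K$ is (K1), with all pairs allowed. Here $S$ may be cylindrical.*

**(II)** *$S$ has a single pole, of order 2, and $\mathcal K$ is (K2).*

**(III)** *$S$ has poles of orders $3,3,2,\dots,2$, including a chosen double pole $q$, and $\mathcal K$ is (K1) for arcs with at least one end on $q$.*

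*If a covering of $Y(S)^\circ$ is trivial over $U_v^\circ$ for every vertex $v$ of $\mathcal K$, then it is trivial.*

The proof occupies this section. Lemmas 3.1 and 3.2 and Proposition 4.3 give sections $s_v$ over the $U_v^\circ$, with $s_v=s_{v'}$ on $U^\circ_{v\cup v'}$ for every edge.

Call $A$ a *disc system* if $S_A$ is a disc, and a *ring system* if $S_A$ is an annulus. For these, $U_A$ is contractible by Proposition 4.1(a). We consider only those with $U_A\subset Y(S)^\circ$. It suffices to prove the following.

> $(\ast)$ There are sections $s_A$ over $U_A$, for all disc and ring systems $A$, such that $s_R$ restricts to $s_D$ whenever $R\subset D$.

Indeed, the disc systems in a full system $F$ are the complements of the spanning trees of its dual graph. They are connected to each other through ring systems, so they define a single section over $U_F$. A system $B$ of $N-1$ arcs contains a ring system $R$, and $s_R$ restricts to the section of every full $F\supset B$. Since the $U_F$ have dense union, we obtain a section over $Y'\cap Y(S)^\circ$. It extends to $Y(S)^\circ$ by Lemma 2.2.

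### 5.1. Systems containing a vertex

Let $A$ be a disc or ring system. Call a set $B\subset A$ of at most four arcs *special* if $X_B$ is symmetric for $X\in U_A$. If $A$ contains a non-special vertex $v$, put $s_A=s_v|_{U_A}$. We check that this does not depend on $v$. Two vertices give the same section if their union is not special.

**Case (I).** By Lemma 2.1(3), the special sets of size at most 2 are closed under intersection. The empty set is not special. So either all these sets contain one special singleton, or there is at most one of them. Hence the non-special vertices and edges in $A$ form a nonempty connected graph. This proves $(\ast)$ in case (I).

**Case (II).** A vertex gives three poles, so it is never special. If $v$ and $v'$ share one arc, then $S_{v\cup v'}$ has poles of orders $(2,2,2,2)$ or $(4,2)$, so $v\cup v'$ is not special. Suppose they share no arc. If some arc of $v$ is unlinked with some arc of $v'$, pass through that pair. Otherwise the poles have orders $(4,2,2)$, and again $v\cup v'$ is not special.

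**Case (III).** A vertex gives at least three poles, or poles of orders $(5,3)$, so it is never special. Suppose $v\cup v'$ is special. In the corresponding component of $Y(S_{v\cup v'})$, choose a surface with a nonseparating strip. The strip is invariant under the involution, so it has an end on every pole. After a rotation, it ends at a corner coming from $q$.

We obtain a new vertex $u$ and a point of $U_{u\cup v\cup v'}$ in the component of $U_{v\cup v'}$ containing $U_A$. At this point the cut along $u\cup v$ is not symmetric, since otherwise Lemma 2.1(3) would make the cut along $v$ symmetric. The same holds for $u\cup v'$. So $s_v=s_u=s_{v'}$ at this point, and therefore $s_v=s_{v'}$ on $U_A$.

### 5.2. The remaining systems in case (III)

These are the ring systems $R$ with no arc ending on $q$. Choose $f\in R$. Both copies of $f$ lie on the other pole of $S_R$, so $S_{R\setminus f}$ is a pair of pants, with poles $q,\beta_1,\beta_2$. The set $U_{R\setminus f}$ is contractible. For each admissible arc $e$ from $q$ to $\beta_1$ or $\beta_2$, the section $s_{(R\setminus f)\cup e}$ therefore extends to a section $t_e$ over $U_{R\setminus f}$.

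If $e$ and $e'$ are disjoint and end on different $\beta_i$, they complete $R\setminus f$ to a disc system, so $t_e=t_{e'}$. If instead they are disjoint only up to free isotopy, then for every $i$ some $\rho^je'$ is disjoint from both $\rho^ie$ and $\rho^{i+1}e$. Lemma 3.3 now shows that all the $t_e$ coincide. Let $s_R$ be their restriction to $U_R$. This proves $(\ast)$ in case (III).

### 5.3. The remaining systems in case (II)

These are the fully linked systems. The zeros have total order $2g$. A disc system has $2g$ arcs, and a ring system has $2g-1$. We use two observations.

**(L1)** If $A$ is fully linked, then $\partial S_A$ has an orientation-preserving involution $\iota$ that exchanges the two copies of each arc, and also the two original sides. If $|A|$ is even, it is the half-turn of a single circle. If $|A|$ is odd, it exchanges two circles. A further arc is linked with all of $A$ exactly when $\iota$ exchanges its endpoints. Explicitly, $\iota$ matches the $i$th source corner from the left with the $i$th sink corner from the right.

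**(L2)** A disc system that is not fully linked contains at most one fully linked ring system. Otherwise it has exactly one unlinked pair. The two arcs of this pair are then adjacent at both ends and give a pole with two sides, which is impossible.

Let $R$ be a fully linked ring system. Each pole of $S_R$ has $2g$ sides. A *rung* is an admissible arc joining the two poles. A rung $e$ is *bad* if $R\cup e$ is fully linked, and *good* otherwise. The map $\rho$ preserves both classes. For good $e$, extend $s_{R\cup e}$ to a section $t_e$ over $U_R$.

**Claim 1.** *If $e$ is good and $e'=\rho e$, then $t_e=t_{e'}$.*

The two sides over which the endpoints slide are not exchanged by $\iota$. So one of them is a copy of some $f\in R$, and the other is not a copy of $f$. The surface $W=S_{R\setminus f}$ is a torus with one pole. In it, $f$ joins opposite corners $x,x^*$, the arc $e$ joins $x$ to some $y$, and $e'$ joins $x^*$ to $y+1$. Here $x<y<y+1<x^*$ in cyclic order. Consider the cyclic sequence
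$$f,\quad e',\quad \rho_We,\quad \rho_W^{-1}e',\quad e. \tag{3}$$

Any two consecutive arcs in (3) cut $W$ into a disc. Indeed, flipping $f$ in $\{f,e'\}$ gives $\{\rho_We,e'\}$. Flipping $e'$ backwards in this pair gives $\{\rho_We,\rho_W^{-1}e'\}$. Applying $\rho_W^{-1}$ to $\{\rho_We,e'\}$ gives $\{e,\rho_W^{-1}e'\}$.

So (3) defines a loop in $Y(W)$, passing through the contractible sets attached to the five arcs and the five pairs. This loop is null-homotopic. If $W$ has one zero, this is Proposition 4.1(b). In general, all the zeros lie in a disc disjoint from the five arcs. Replace them by a single zero, fill the resulting loop by a disc, and break up the zero over this compact disc by the local surgery of [KZ2, §4.2].

Among the arcs (3), only $f$ joins opposite corners. By (L1), the other four ring systems are not fully linked, so §5.1 makes the sections agree along the rest of the loop. As the loop is null-homotopic, they also agree across $U_R$. This proves Claim 1.

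**Claim 2.** *If $e,e'$ are distinct disjoint good rungs, then $t_e=t_{e'}$.*

The two rungs cut $S_R$ into two polygons. Suppose the first contains zeros of total order $m$, where $0<m<2g$. It has $i_1$ sides on one pole and $i_2$ on the other, with $i_1+i_2=2m$. If $i_1=i_2$, replace $e'$ by $\rho e'$, which is still disjoint from $e$. So we may assume $|i_1-i_2|\ge2$.

Then some $f\in R$ has one copy on each polygon, and $(R\setminus f)\cup\{e,e'\}$ is a disc system. By (L2), neither $(R\setminus f)\cup e$ nor $(R\setminus f)\cup e'$ is fully linked. Hence $s_{R\cup e}=s_{R\cup e'}$ on the nonempty set $U_{R\cup\{e,e'\}}$. This proves Claim 2.

Number the zeros $z_1,\dots,z_n$ so that $z_n$ has the largest order. Call two disjoint rungs *adjacent* if one of the polygons between them contains just one zero, and that zero is not $z_n$.

Any two rungs are connected by adjacencies and powers of $\rho$. Indeed, they become freely isotopic after forgetting $z_1,\dots,z_{n-1}$, and a generic isotopy crosses these points one at a time. A crossing of $z_i$ is realized by adjacent rungs with $m_i$ sides between them on each pole.

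Suppose first that the zeros have orders $(2g)$ or $(g,g)$. Every differential on a disc with these zeros is symmetric under the half-turn. A bad rung would then contradict $U_R\subset Y(S)^\circ$, by Lemma 2.1(2). So all rungs are good, all the $t_e$ coincide, and they define $s_R$.

In every other case, $n\geq 2$ and $m_i<g$ for $i<n$. Passing to an adjacent rung shifts the relative position of the endpoints by $2m_i\not\equiv0\pmod{2g}$. So a rung adjacent to a bad rung is good.

Let $D$ be a fully linked disc system. Consider an admissible diagonal $\delta$ of $S_D$ that cuts off a single zero $z_i$ with $i<n$. It cuts off $2m_i+1\le 2g-1$ consecutive sides, no two of them opposite. If $f\in D$ has a copy among these sides, then $\delta$ is a good rung of $D\setminus f$. Let $t(\delta)$ be the restriction of $t_\delta$ to $U_D$. It has three properties.

* It does not depend on $f$, because $(D\cup\delta)\setminus\{f,f'\}$ is not fully linked, by (L2).
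* It equals $t(\rho\delta)$. To see this, apply Claim 1 with $f$ among the $2m_i\ge2$ sides cut off by both diagonals.
* It equals $t(\delta')$ if $\delta'$ cuts off a different zero and is disjoint from $\delta$ up to free isotopy. To see this, rotate the two diagonals until they are centred on opposite copies of one arc $f$, and apply Claim 2.

Free isotopy classes of such diagonals correspond to arcs from the boundary to the $z_i$. For $n=2$ there is only one class. For $n\ge3$ the classes are connected by disjointness, by Lemma 3.3. So all the $t(\delta)$ coincide, and they define $s_D$.

In particular, all rungs $e$ adjacent to a given bad rung of $R$ have the same $t_e$. Together with Claims 1 and 2, this shows that $t_e$ is the same for all good rungs. Let $s_R$ be this section. It restricts to $s_{R\cup e}$ for good and bad $e$ alike. This proves $(\ast)$, and with it Proposition 5.1. ∎

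## 6. One double pole, or two simple poles

**Theorem 6.1.** *Let $S$ be connected of genus $g\ge2999$. If $S$ has a single pole, of order 2, or if $S$ is cylindrical, then $Y(S)^\circ$ is connected and simply connected.*

*Proof.* Suppose first that $S$ has a double pole. Connectedness is Proposition 4.3. Call a nonseparating system $A$ *essential* if $U_A^\circ$ contains a loop that is not null-homotopic in $Y(S)$. Assume for contradiction that $\emptyset$ is essential.

If $A$ is essential and $S_A$ has genus at least 110, we can apply Proposition 5.1 to $S_A$ and the covering induced by the universal cover of $Y(S)^\circ$. Each applicable case gives a vertex $v$ such that $A\cup v$ is essential.

*Choosing the cuts.* Call $A$ *layered* if its arcs can be grouped into ordered blocks that appear as $L,B_1,\dots,B_j,L'$ at the source and as $L,B_j,\dots,B_1,L'$ at the sink. Blocks may be empty. Subsystems of layered systems are layered.

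Let $\kappa$ be the largest size of a fully linked subsystem of $A$. If $A\neq\emptyset$ is layered, then $S_A$ has $|A|-\kappa$ double poles, together with one pole of order $\kappa+2$ if $\kappa$ is even, or two poles of order $(\kappa+3)/2$ if $\kappa$ is odd.

Begin with case (II). This gives $\kappa=1$ and $|A|-\kappa=1$, and the latter quantity never decreases. From then on, use case (III) whenever $A$ is layered with $\kappa=3$, and case (I) otherwise. Each step raises $\kappa$ by at most 1. A step of type (III) leaves a pole of order 3, so it cannot produce a layered system with $\kappa=4$. Thus every layered system we meet has $\kappa\le3$ and gives at least $|A|-2$ poles.

Stop when $S_A$ has genus $h=109$, and let $p$ be its number of poles. Since $A$ is essential, Proposition 4.1(c) gives $p\le438$. Then $|A|=2g+1-2h-p>p+2$, so $A$ is not layered.

*Creating many poles.* Form a framed surface $T$ by replacing $S_A$ with $p$ discs, each containing one zero of order $\ge0$. Then $A$ is a full system of $T$, and $T$ has genus
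$$g_T=g-h-p+1\ge2453 .$$
Take a point of $U_A\subset Y(T)$ and forget its zeros of order 0. The resulting differential is not symmetric. Otherwise its involution would preserve every strip and reverse their left-to-right order, so its strips would be fully linked and $A$ would be layered.

Apply Lemma 4.2 to this differential, carrying the forgotten points along. We find a full system $A''$, realized in the same component of $Y(T)$, that contains a system $A'$ of $g_T-2$ arcs giving $g_T-1$ poles.

By Lemma 2.2, $A$ is joined to $A''$ by full systems that differ by one arc at a time. Each such change is an iterated flip. Indeed, cutting along the common arcs gives a connected one-dimensional space, on which rotation simply rotates the period.

Flips take place in a neighbourhood of the arcs and the boundary, so we can perform the same flips in $S$. They keep the system nonseparating, and they homotope $U_A$ into $U_{A''}\subset U_{A'}$. The connected surface $S_{A'}$ has $g_T-1\ge2452$ poles and genus $h+p+1\le548$. Since $2452\geq4\cdot548+3$, Proposition 4.1(c) shows that $U_{A'}$ is simply connected. This contradicts the essentiality of $A$.

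*The cylindrical case.* Cutting along one arc $a$ gives a single double pole, so every $U_a^\circ$ is connected and simply connected. These sets cover $Y(S)^\circ$, by Lemma 2.1(2). Lemma 3.2 and Proposition 4.3 give connectedness, and Proposition 5.1(I) gives simple connectivity. ∎

## 7. Proof of Theorem A

Let $\Sigma$ be a closed surface of genus $g\ge3000$ with zeros and framing $\phi$. Let $P\subset\mathcal T_{g,n}$ be the locus of non-symmetric projectivized differentials with framing $\phi$. We show that $P$ is connected and simply connected. Then $P$ is a component of the preimage of $\mathcal C$, its stabilizer is $\mathrm{Mod}_{g,n}[\phi]$, and Theorem A follows.

Let $\mathcal Y$ be the space of non-symmetric differentials $(X,\omega)$ with framing $\phi$ and a regular point $x$, marked relative to the zeros and the upward direction at $x$. It is a bundle over $P$. The fibre is $\mathbb R_{>0}$ times the universal cover of the unit tangent bundle of the punctured surface, and is contractible. So it suffices to treat $\mathcal Y$.

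Blow up $\Sigma$ at $x$, put a source at the top and a sink at the bottom of the new circle, and let $\mathcal K$ be the complex (K3). A piecewise smooth simple loop at $x$ avoiding the zeros is *monotone* if $\operatorname{Im}\omega>0$ along it. A monotone loop is admissible and nonseparating. Two loops meeting only at $x$ are linked exactly when they cross there.

For a simplex $A$ of $\mathcal K$, let $W_A\subset\mathcal Y$ be the open set where $A$ is represented by monotone loops meeting only at $x$.

**Lemma 7.1.** *The set $W_A$ is nonempty if $|A|\le3$, connected if $|A|\le2$, and simply connected if $|A|=1$.*

*Proof.* Let $V_A\subset W_A$ be the subset where the loops are closed geodesics.

*One loop.* Cut along a monotone loop $a$ and insert a horizontal segment of length $t$ at each of its points, keeping $x$ at the midpoint of its segment. The periods along this path do not depend on the representative of $a$, so this defines a continuous deformation of $W_a$. For large $t$ it moves any compact set into $V_a$.

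On $V_a$, cut along $a$, attach two half-infinite cylinders, and multiply by $-i$. This maps $V_a$ onto $Y(S)^\circ$ for a cylindrical surface $S$ of genus $g-1$. Here symmetry is preserved in both directions, as in Lemma 2.1. A point of a fibre is a choice of one point in the universal cover of each half-infinite cylinder, so the fibres are contractible. By Theorem 6.1, $W_a$ is connected and simply connected.

*Two loops.* Cutting along $a\cup b$ leaves a surface bounded by a quadrilateral with monotone sides. Attach horizontal half-lines on its left and right, and half-planes above and below. The result is a differential $X'$ of genus $g-1$ with one double pole.

Inside $X'$, move the left and right vertices of the quadrilateral horizontally outwards by $t$, shearing its sides. For large $t$, the sides can then be straightened by a horizontal homotopy within the attached region. Opposite sides remain monotone translates of each other throughout. Regluing gives a path in $W_{\{a,b\}}$ that ends in $V_{\{a,b\}}$.

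A point of $V_{\{a,b\}}$ is given by a marked differential $X'$ and a parallelogram with upward sides that bounds a neighbourhood of the pole. Any two such parallelograms can be joined after enlarging them. If $X'$ is symmetric, a centred parallelogram gives a symmetric closed surface, so this case does not occur in $\mathcal Y$. The non-symmetric $X'$ form a connected space by Proposition 4.3. Hence $W_{\{a,b\}}$ is connected.

*Nonemptiness.* Let $a\in A$ be rightmost at the source. The other loops define a nonseparating system $B$ in the cylindrical surface $S$. Choose a point of $U_B^\circ$, which is nonempty by Proposition 4.3, and shear it vertically so that its two cylinders have horizontal closed geodesics.

Truncate the cylinders far out. Bend the vertical lines slightly inside them, so that they meet at one point of each boundary circle, in the prescribed isotopy classes. Glue the two circles and rotate by $\pi/4$. All loops of $A$ are now monotone. ∎

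**Lemma 7.2.** *The sets $W_a$ cover $\mathcal Y$. Suppose $X\in W_a\cap W_b$ has minimal horizontal flow. Then there is an edge path $a=c_0,\dots,c_r=b$ in $\mathcal K$ with $X\in W_{\{c_i,c_{i+1}\}}$ for all $i$.*

*Proof.* Follow a generic upward ray from $x$ until it first returns to a short horizontal segment through $x$. Bending its last part gives a monotone loop, which proves the first assertion.

For the second, we use surgery as in [Hat]. Put $a$ and $b$ in general position. If they meet away from $x$, let $y$ be the last such point along $a$. Follow $b$ up to $y$, and then follow $a$ to $x$. After a small perturbation, this is a monotone loop that meets $b$ only at $x$ and meets $a$ fewer times than $b$ does. By induction, we may assume that $a$ and $b$ meet only at $x$.

If they cross there, we are done. Otherwise, say $a$ lies to the left of $b$. By minimality, there is a horizontal segment from the right side of $b$ to the left side of $a$ whose interior misses both. Leave $x$ along the right side of $b$, follow this segment tilted slightly upwards, and return along the left side of $a$. This monotone loop crosses both $a$ and $b$ at $x$ and meets them nowhere else. ∎

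By Lemma 3.2, $\mathcal K$ is connected and simply connected. So $\mathcal Y$ is connected, by Lemmas 7.1 and 7.2. Lemma 3.1 gives sections $s_a$ of its universal cover over the $W_a$, compatible along edges. By Lemma 7.2, $s_a=s_b$ on a dense subset of $W_a\cap W_b$, and hence on all of it. The universal cover therefore has a section, and $\mathcal Y$ is simply connected. This proves Theorem A. ∎

## 8. Proof of Theorem B

Choose $g$ disjoint one-holed tori in $\Sigma$ avoiding the zeros, and in each a nonseparating curve with $w=0$. Complete these curves and the boundaries of the tori to a pants decomposition. Each of its $r=3g-3+n$ curves is separating or has $w=0$. By (1), the group $\Lambda\cong\mathbb Z^r$ generated by their Dehn twists preserves $\phi$, and hence preserves $P$.

In the Maskit–Kra coordinates [Kr], the Stein manifold $\mathcal T_{g,n}$ is a domain in $\mathbb C^r$, and each of these twists acts by a translation of one coordinate. So $\mathcal T_{g,n}/\Lambda$ is a locally pseudoconvex domain in $(\mathbb C^*)^r$, and is therefore Stein. Its closed submanifold $P/\Lambda$ is Stein of complex dimension $2g-2+n<r$. By the Andreotti–Frankel theorem,
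$$H_r(P/\Lambda;\mathbb Q)=0 .$$

If $P$ were rationally acyclic, this group would equal $H_r(\mathbb Z^r;\mathbb Q)\ne0$. So $P$ is not rationally acyclic. Since $P$ is simply connected, the rational Hurewicz theorem gives $\pi_k(P)\otimes\mathbb Q\ne0$ for some $k\ge2$. By Theorem A, $P$ is the orbifold universal cover of $\mathcal C$.

Finally, the tautological line bundle on $P$ is a power of the cotangent line at the first zero, which is topologically trivial on $\mathcal T_{g,n}$. So the unprojectivized component is covered by a space homeomorphic to $P\times\mathbb C^*$, and it has the same higher homotopy groups. ∎
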